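# Boundedness in every dimension and sharp front propagation for the density-suppressed motility model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the system $u_t=\Delta(\gamma(v)u)+u(a-bu)$, $\tau v_t=D\Delta v-v+u$, with no restriction on the dimension $N$ or on the positive constants $a,b,\tau,D$. For every bounded positive motility $\gamma$, solutions are global and uniformly bounded. An arbitrarily small linear death rate already suffices. If $\gamma\le\gamma(0)$, a localized colony at time $t$ fills a ball of radius
$$2\sqrt{a\gamma(0)}\,t-\tfrac{N+2}{2}\sqrt{\gamma(0)/a}\,\log t+O(1),$$
and travelling waves exist exactly for the speeds $c\ge2\sqrt{a\gamma(0)}$. These results include the Turing-unstable regime. The main tool is a monotonicity formula for $u_t\le\Delta(\mu u)$ that uses only upper and lower bounds on $\mu$. It also gives global smooth solutions of the triangular Shigesada–Kawasaki–Teramoto system without self-diffusion in every dimension.

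## 1. Introduction

The system
$$u_t=\Delta(\gamma(v)u)+F(u,v),\qquad \tau v_t=D\Delta v-v+u, \tag{1.1}$$
with $F=u(a-bu)$ and $\gamma$ decreasing, was proposed in [20, 9] to describe expanding colonies of engineered *E. coli* that form stripes behind their front. We address two basic questions about it. Can self-trapping drive the density to infinity? Where is the front?

Throughout, $\tau,D>0$, $N\ge1$, and $\gamma\in C^3([0,\infty))$ is positive. The set $\Omega$ is either $\mathbb R^N$ or a smooth bounded domain, and in the second case we impose $\partial_\nu u=\partial_\nu v=0$. Fix $\alpha\in(0,1)$. Initial data are *admissible* if they are nonnegative, have finite $C^{2+\alpha}(\overline\Omega)$ norm, and satisfy the boundary condition.

### 1.1 Previous results

**Boundedness.** For the logistic source on bounded domains, Jin, Kim and Wang [17] proved boundedness when $N=2$. For $N\ge3$ it was known when $b$ is sufficiently large [23]. For $F=0$ and $\gamma=e^{-v}$, solutions are global but can blow up in infinite time [10, 11].

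Xiao and Jiang [24, Introduction] asked whether every superlinear degradation prevents this blow-up in every dimension. They proved that it does when $N\le3$, $\gamma=e^{-v}$, and the degradation grows at most like $u\log u$. This excludes the logistic source.

**Propagation.** Li and Wang [19] considered $\gamma=(1+v)^{-m}$ and $\tau=D=1$. They excluded waves with $c<2\sqrt a$ and constructed waves when $b$ is large. In their preprint the conditions are $b\ge b^*(m,a)>3m$ and $2\sqrt a\le c\le c^*(a,b,m)$.

The state $(a/b,a/b)$ is Turing unstable exactly when
$$-\tfrac ab\,\gamma'(a/b)>\big(\sqrt{\gamma(a/b)}+\sqrt{aD}\big)^2, \tag{1.2}$$
and $b>3m$ rules this out. I know of no result that locates the front in the Cauchy problem for (1.1) with general parameters, even to leading order. For the classical Keller–Segel model, see [22] for spreading speeds under strong damping and [16] for waves under strong chemotaxis.

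**The triangular SKT system.** This is the competition model
$$\begin{aligned}u_t&=\Delta\big((d_1+a_{12}v)u\big)+u(r_1-b_1u-c_1v),\\ v_t&=\Delta\big((d_2+a_{22}v)v\big)+v(r_2-b_2u-c_2v).\end{aligned} \tag{1.3}$$
Global smooth solutions were obtained by Lou, Ni and Wu [21] for $N=2$, and by Choi, Lui and Yamada [7] for small cross-diffusion. For large cross-diffusion, the best result I know is that of Bouton, Desvillettes and Dietert [5]. It gives global strong solutions for $N\le4$ and $a_{22}=0$. See [3] for recent blow-up criteria.

### 1.2 New results

**Theorem 1 (boundedness).** *Let $\gamma$ be bounded. Let $F\in C^1([0,\infty)^2)$ satisfy $F(0,v)\ge0$ and*
$$F(u,v)\le A-\kappa u$$
*for some $A\ge0$ and $\kappa\in\mathbb R$. For all $N$ and all admissible data, (1.1) has a unique global classical solution. If $\kappa>0$, it is bounded in $C^{2+\alpha,1+\alpha/2}(\overline\Omega\times[0,\infty))$.*

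This covers every logistic source and every superlinear degradation, so it answers the question of [24] for the fully parabolic system. No monotonicity of $\gamma$ and no condition on its decay are needed. By [10, 11], boundedness can fail when $\kappa=0$.

**Theorem 2 (SKT system).** *Let $d_1,d_2>0$ and let the other coefficients in (1.3) be nonnegative. For all $N$ and all admissible data, (1.3) has a unique global classical solution. It is uniformly bounded if $b_1,c_2>0$.*

In the next two theorems,
$$F=u(a-bu)\ \text{ with }a,b>0,\qquad \gamma(v)\le\gamma(0)\ \text{ for all }v\ge0 .$$
Put
$$c_*=2\sqrt{a\gamma(0)},\qquad X(t)=c_*t-\frac{N+2}{2}\sqrt{\frac{\gamma(0)}a}\,\log t,\qquad K_0=\sup_{v\ge0}\frac{\gamma'(v)^2}{\gamma(v)}\in[0,\infty].$$

**Theorem 3 (position of the front).** *Let $\Omega=\mathbb R^N$, and let the data be admissible and compactly supported, with $u_0\not\equiv0$.*

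1. *There are $C,\beta>0$ such that $u+v\le Ce^{-\beta(|x|-X(t))}$ for all $x$ and all $t\ge1$.*
2. *For every $L>0$, $\ \inf\{u(x,t):t\ge1,\ |x|\le X(t)+L\}>0$.*
3. *If $aK_0<16Db^2$, then $(u,v)(x,t)\to(a/b,a/b)$ as $t\to\infty$ and $X(t)-|x|\to\infty$.*

Thus, for small $\varepsilon$, the set $\{u(\cdot,t)\ge\varepsilon\}$ lies between the balls of radii $X(t)$ and $X(t)+C_\varepsilon$. This is the Bramson–Gärtner law [6, 12] of the Fisher–KPP equation. Parts 1 and 2 hold for all parameters, including those satisfying (1.2). Whatever pattern forms in the wake, it displaces the front by only a bounded amount. We do not prove that stripes form.

A *travelling wave* is a bounded positive solution $(U,V)(x\cdot e-ct)$, $|e|=1$, with $(U,V)(+\infty)=(0,0)$ and $\liminf_{z\to-\infty}U(z)>0$.

**Theorem 4 (travelling waves).** *A travelling wave of speed $c$ exists if and only if $c\ge c_*$. If $aK_0<16Db^2$, every travelling wave tends to $(a/b,a/b)$ at $-\infty$.*

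### 1.3 Standard facts

Let $H_s=e^{s\Delta}$ be the heat semigroup on $\Omega$, with the Neumann condition if $\Omega$ is bounded. Let $h_s(x,y)$ be its kernel. We use the following linear results.

**(L1)** For $0<s\le1$ (see [13]),
$$C^{-1}s^{-N/2}e^{-C|x-y|^2/s}\le h_s(x,y)\le Cs^{-N/2}e^{-|x-y|^2/(Cs)} .$$

**(L2)** Suppose $d(x,t)$ lies between two positive constants. Then the Neumann Green function $\Gamma(x,t;y,t-s)$ of $\partial_t-\nabla\cdot(d\nabla)$ satisfies the upper bound in (L1), with $C$ depending only on these constants and on $\Omega$ [2, 8].

**(L3)** The local estimates for uniformly parabolic equations hold in the interior and up to a Neumann boundary [18]. We use:

- the De Giorgi–Nash–Moser bound for subsolutions and Hölder estimate for solutions, for divergence-form equations with bounded coefficients;
- the $W^{2,1}_q$ estimate, for uniformly continuous leading coefficients;
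- the Schauder estimate.

By (L1), there is $\Lambda\ge2$ such that for each $\vartheta\in(0,1]$,
$$h_\sigma\le C_\vartheta\,h_{\sigma'}\quad\text{if }\ \sigma\in[\vartheta s,2s],\ \ \sigma'\in[\Lambda s,2\Lambda s],\ \ 2\Lambda s\le1. \tag{1.4}$$
Likewise, for every sufficiently large $k$,
$$\Gamma(x,t;y,t-\sigma)\le C_k\,h_{k\sigma}(x,y)\quad\text{if }k\sigma\le1. \tag{1.5}$$

Both (1.1) and (1.3) have the form
$$u_t=\Delta(\gamma(v)u)+F(u,v),\qquad v_t=\nabla\cdot(d(v)\nabla v)+G(u,v). \tag{1.6}$$
Here $\gamma,d\in C^3$ are positive, $F,G\in C^1$, $F(0,v)\ge0$ and $G(u,0)\ge0$.

The local theory of (1.6) is standard; compare [1]. Given $(\tilde u,\tilde v)$, one solves in turn
$$v_t=d(\tilde v)\Delta v+d'(\tilde v)|\nabla\tilde v|^2+G(\tilde u,\tilde v),\qquad u_t=\Delta(\gamma(v)u)+F(\tilde u,\tilde v).$$
By (L3), for short times this map preserves a ball of $C^{1+\alpha,(1+\alpha)/2}$ and is a contraction for the $C^{1,0}$ norm. This gives a unique local solution in $C^{2+\alpha,1+\alpha/2}$, which is nonnegative by the maximum principle. It continues as long as its $C^{2+\alpha}$ norm stays bounded. "Classical solution" always refers to this class.

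## 2. A monotonicity formula

In this section $u\ge0$ satisfies
$$u_t\le\Delta(\mu u)+A-\kappa u\quad\text{in }\Omega\times[0,T),\qquad 0\le\mu_0\le\mu(x,t)\le\mu_1, \tag{2.1}$$
with $A\ge0$, $\mu_1>0$ and $\partial_\nu(\mu u)=0$. We assume that $u$ and $\mu u$ are bounded in $C^{2,1}$ on each $[0,T']$ with $T'<T$, and that
$$T<\infty\quad\text{or}\quad\kappa>0. \tag{2.2}$$
Put $t_1=\min(1,T/2)$. Constants may depend on the solution on $[0,t_1]$, and on $T$ if it is finite. They are uniform in $t<T$.

For $0\le r\le s$, define the function of $x$
$$M(r,s,t)=\int_r^sH_\sigma u(t)\,d\sigma,$$
and set
$$\omega(s)=\sup_{t<T}\|M(0,s,t)\|_\infty .$$

**Lemma 2.1 (monotonicity formula).** *For $0\le h\le t<T$, pointwise in $x$,*
$$M(r,s,t)\le e^{-\kappa h}M(r+\mu_0h,\ s+\mu_1h,\ t-h)+A\int_0^he^{-\kappa\theta}(s+\mu_1\theta)\,d\theta. \tag{2.3}$$
*In particular, $\omega(s)\le C(1+s)$.*

*Proof.* We have $H_\sigma\Delta(\mu u)=\partial_\sigma H_\sigma(\mu u)$. Also $\partial_sM=H_su$ and $\partial_rM=-H_ru$. Since $H_\sigma$ preserves order,
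$$\partial_tM\le H_s(\mu u)-H_r(\mu u)+As-\kappa M\le\mu_1\partial_sM+\mu_0\partial_rM+As-\kappa M. \tag{2.4}$$
Hence $y(\theta)=M(r+\mu_0\theta,s+\mu_1\theta,t-\theta)$ satisfies $y'\ge\kappa y-A(s+\mu_1\theta)$. Integration gives (2.3).

For the last claim take $h=t$. The first term on the right of (2.3) is then at most $e^{-\kappa t}(s+\mu_1t)\|u(0)\|_\infty$. By (2.2), both terms are at most $C(1+s)$. ∎

The last bound is in the spirit of the estimate on $(I-\Delta)^{-1}u$ due to Fujie and Jiang [10]. Letting $r$ and $s$ move yields the next two lemmas. The first controls a *parabolic* potential of $u$ without any positive lower bound on $\mu$.

**Lemma 2.2.** *If $k\ge2\mu_1$ and $0<\delta\le\min(t,1)$, then*
$$\int_0^\delta H_{k\sigma}u(t-\sigma)\,d\sigma\le C_k\big(\omega(k\delta)+\delta\big).$$

*Proof.* Let $y(\sigma)=M(0,k\sigma,t-\sigma)$. By (2.4) and $\partial_rM\le0$,
$$y'(\sigma)\ge(k-\mu_1)H_{k\sigma}u(t-\sigma)-Ak\sigma-|\kappa|\,\omega(k\sigma).$$
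Integrate over $(0,\delta)$, using $y(0)=0$ and $y(\delta)\le\omega(k\delta)$. ∎

**Lemma 2.3.** *If $\mu_0>0$, then $\omega(s)\to0$ as $s\to0$.*

*Proof.* We use hole filling. Let $s$ be small, $h=s/\mu_1$ and $\vartheta=\mu_0/\mu_1$. If $t<h$, then $t\le t_1$ and $M(0,s,t)\le Cs$. If $t\ge h$, Lemma 2.1 gives
$$M(0,s,t)\le M(\vartheta s,2s,t-h)+Cs .$$
By (1.4), there is $C_1$ independent of $s$ such that
$$M(\vartheta s,2s,t-h)\le C_1M(\Lambda s,2\Lambda s,t-h).$$
Add $C_1M(\vartheta s,2s,t-h)$ to both sides. The two intervals of integration do not overlap, so
$$(1+C_1)M(\vartheta s,2s,t-h)\le C_1\,\omega(2\Lambda s).$$
Therefore
$$\omega(s)\le\frac{C_1}{1+C_1}\,\omega(2\Lambda s)+Cs .$$
Since $\omega$ is finite and nondecreasing, $\omega(0+)=0$. ∎

Thus $u(t)$ lies in the Kato class, uniformly in $t$. It is classical that this implies form boundedness, and we include the short proof. Lemmas 2.3 and 2.4 play the role of the Hölder and interpolation estimates of [5].

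**Lemma 2.4.** *Let $\mu_0>0$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $t<T$ and $\varphi\in C^1_c(\overline\Omega)$,*
$$\int u(t)\varphi^2\le\varepsilon\int|\nabla\varphi|^2+C_\varepsilon\int\varphi^2 .$$

*Proof.* Choose $s\le1/(2\Lambda)$ with $\omega(s)\le\varepsilon/2$, and let $Z=\varepsilon/2+M(0,s,t)$. Then
$$\varepsilon/2\le Z\le\varepsilon,\qquad -\Delta Z=u-H_su,\qquad \partial_\nu Z=0 .$$
Testing with $\varphi^2/Z$ gives
$$\int\frac{u-H_su}{Z}\,\varphi^2=\int\Big(\frac{2\varphi\nabla\varphi\cdot\nabla Z}{Z}-\frac{\varphi^2|\nabla Z|^2}{Z^2}\Big)\le\int|\nabla\varphi|^2 .$$
Finally, $H_su\le C\omega(2\Lambda s)/s$ by (1.4). ∎

## 3. Proofs of Theorems 1 and 2

**Proposition 3.1.** *Let $(u,v)$ be a nonnegative classical solution of (1.6) on $[0,T)$. Suppose that $v$ is bounded, that (2.2) holds, and that along the solution*
$$F\le A-\kappa u,\qquad |G|\le C(1+u).$$
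*Then $(u,v)$ is bounded in $C^{2+\alpha,1+\alpha/2}(\overline\Omega\times[0,T))$.*

*Proof.* Both $\mu=\gamma(v)$ and $d(v)$ lie between positive constants, so all of Section 2 applies.

*Step 1: $v$ is uniformly continuous.* Fix $k\ge2\mu_1$ as in (1.5), for the operator $\partial_t-\nabla\cdot(d(v)\nabla)$. Let $\delta$ be small and $t_0\in[\delta,T)$. On $[t_0-\delta,t_0]$ write $v=v_1+v_2$, where $v_1$ solves the homogeneous linear equation with initial value $v(t_0-\delta)$. By Duhamel's formula, (1.5) and Lemma 2.2,
$$|v_2|\le C\big(\omega(k\delta)+\delta\big).$$
By Lemma 2.3, this tends to $0$ with $\delta$.

The function $v_1$ is bounded by $\sup v$. By (L3), it has a Hölder bound on $\overline\Omega\times[t_0-\delta/2,t_0]$ that depends on $\delta$ but not on $t_0$. Since $v$ is also Lipschitz on $\overline\Omega\times[0,t_1]$, it is uniformly continuous on $\overline\Omega\times[0,T)$.

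*Step 2: local $L^q$ bounds.* Let $\theta=t_1/3$ and $Q_j=\Omega_j\times(t_0-j\theta,t_0)$. Here $\Omega_j=B_j(x_0)$ if $\Omega=\mathbb R^N$, and $\Omega_j=\Omega$ otherwise. Fix $q>N+2$, put $p=q-1$, and let $t_0\ge t_1$.

The function $w=\int_0^vd(s)\,ds$ is bounded and satisfies
$$w_t=d(v)\Delta w+d(v)G,\qquad \partial_\nu w=0 .$$
By Step 1, the $W^{2,1}_q$ estimate holds with a constant independent of $(x_0,t_0)$. We combine it with the Gagliardo–Nirenberg inequality $\|\nabla w\|_{2q}^2\le C\|w\|_\infty\|w\|_{W^{2,q}}$ on $\Omega_2$. This gives
$$\|w\|^q_{W^{2,1}_q(Q_2)}+\iint_{Q_2}|\nabla v|^{2q}\le C\Big(1+\iint_{Q_3}u^q\Big). \tag{3.1}$$

Let $\zeta$ be a cutoff equal to $1$ on $Q_1$. It vanishes near the bottom of $Q_2$ and, if $\Omega=\mathbb R^N$, near its lateral boundary. Multiply
$$u_t=\nabla\cdot\big(\gamma(v)\nabla u+u\gamma'(v)\nabla v\big)+F \tag{3.2}$$
by $\zeta^2u^{p-1}$ and integrate. Young's inequality, the upper bound on $F$, and (3.1) give
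$$\iint|\nabla(\zeta u^{p/2})|^2\le C\iint_{Q_2}\big(1+u^p+u^p|\nabla v|^2\big)\le C\Big(1+\iint_{Q_3}u^q\Big).$$

Now apply Lemma 2.4 at each time with $\varphi=\zeta u^{p/2}$. Its left side is $\int\zeta^2u^q$. Its last term is absorbed using $C_\varepsilon u^p\le\frac12u^q+C'_\varepsilon$. We obtain
$$\iint_{Q_1}u^q\le C\varepsilon\iint_{Q_3}u^q+C''_\varepsilon, \tag{3.3}$$
with $C$ independent of $\varepsilon$.

For $T'\in(t_1,T)$, let $Y<\infty$ be the supremum of $\iint_{Q_1}u^q$ over all $x_0$ and all $t_0\in[\theta,T']$. The cylinders with $t_0\le t_1$ contribute at most a constant. For $t_0\in[t_1,T']$, the cylinder $Q_3$ is covered, up to a null set, by a fixed number of the cylinders in the definition of $Y$. So (3.3) gives $Y\le C\varepsilon Y+C_\varepsilon$. Taking $\varepsilon$ small bounds $Y$ independently of $T'$.

*Step 3: conclusion.* By (3.1) and $q>N+2$, the gradient $\nabla v$ is uniformly bounded and Hölder continuous. Thus (3.2) is a linear divergence-form equation with bounded coefficients, and $F\le A+|\kappa|u$. The local bound for subsolutions and Step 2 show that $u$ is bounded.

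Then $F$ is bounded, so $u$ is uniformly Hölder continuous. Schauder estimates for $w$, and then for $u$, give uniform $C^{2+\alpha',1+\alpha'/2}$ bounds for some $\alpha'>0$. A second application gives the exponent $\alpha$. ∎

**Proof of Theorem 1.** Let $T$ be the maximal existence time, and suppose that (2.2) holds. Then (2.1) holds with $\mu_0=0$ and $\mu_1=\sup\gamma$.

Using (L1), choose $k\ge2\mu_1$ so large that $h_{D\sigma/\tau}\le Ch_{k\sigma}$ for $k\sigma\le1$. Let $\delta=\min(t_1,1/k)$. For $t\ge\delta$,
$$v(t)=e^{-\delta/\tau}H_{D\delta/\tau}v(t-\delta)+\frac1\tau\int_0^\delta e^{-\sigma/\tau}H_{D\sigma/\tau}u(t-\sigma)\,d\sigma .$$
Lemmas 2.1 and 2.2 give
$$\|v(t)\|_\infty\le e^{-\delta/\tau}\|v(t-\delta)\|_\infty+C .$$
So $v$ is bounded and Proposition 3.1 applies. If $T<\infty$, this contradicts maximality. Hence $T=\infty$, and for $\kappa>0$ we have the uniform bound. ∎

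**Proof of Theorem 2.** Here $\gamma=d_1+a_{12}v$ and $d=d_2+2a_{22}v$. The maximum principle gives $v\le e^{r_2t}\|v_0\|_\infty$, and $F\le r_1u$. So Proposition 3.1 excludes a finite maximal time.

If $b_1,c_2>0$, then $v\le\max(\|v_0\|_\infty,r_2/c_2)$ and $F\le A-u$ for some $A$. Proposition 3.1 then applies with $T=\infty$. ∎

## 4. Proof of Theorem 3

Measure $u,v$ in units of $a/b$, time in units of $1/a$, and length in units of $\sqrt{\gamma(0)/a}$. The system becomes
$$u_t=\Delta(\gamma(v)u)+u(1-u),\qquad\tau v_t=D\Delta v-v+u,\qquad0<\gamma\le\gamma(0)=1. \tag{4.1}$$
The new values of $\tau$, $D$ and $K_0$ are $a\tau$, $aD/\gamma(0)$ and $a^2K_0/(b^2\gamma(0))$. So the condition $aK_0<16Db^2$ becomes $K_0<16D$. Up to an additive constant,
$$X(t)=2t-\ell\log t,\qquad \ell=\frac{N+2}2 .$$

Moving Dirichlet boundaries were used to obtain logarithmic corrections in [14], and for a nonlocal equation in [4]. Here the coupling is of order one near the front and enters the top-order terms. For the upper bound we therefore use test functions that work simultaneously for every diffusivity in $(0,1]$.

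We will twice use the inequality
$$\frac yt+\frac1{(1+y)^2}\ge\frac14\,t^{-2/3}\qquad(y\ge0,\ t\ge1). \tag{4.2}$$
It follows by separating the cases $y\ge t^{1/3}$ and $y<t^{1/3}$.

### 4.1 The upper bound

By Theorem 1, $u$ solves a linear uniformly parabolic equation with bounded coefficients. So $u>0$ for $t>0$. Comparison with exponentials gives, for every $\lambda>0$,
$$u+v\le C_\lambda e^{C_\lambda t-\lambda|x|}. \tag{4.3}$$
By interpolation, the derivatives up to order two also decay faster than any exponential. This justifies the integrations by parts below. Since $u$ is bounded, (4.3) also gives, for every hyperplane $\Pi$,
$$\int_\Pi u(t)\le Ct^{N-1}\qquad(t\ge1). \tag{4.4}$$

Write $x=(x_1,x')$. All constants below are independent of the choice of the $x_1$ direction. Let $y=x_1-\xi(t)$ for a smooth function $\xi$. Suppose that $\varphi\ge0$ on $\{y\ge0\}$, that $\varphi=0$ on $\{y=0\}$, and that
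$$\varphi_t+\Delta\varphi+\varphi\le0,\qquad\varphi_t+\varphi\le0\qquad\text{in }\{y>0\}. \tag{4.5}$$
Then $\varphi_t+\gamma(v)\Delta\varphi+\varphi\le0$, since this is a convex combination of the two expressions. Green's formula gives
$$\frac d{dt}\int_{y>0}u\varphi\,dx\le\int_{y=0}u\,\partial_1\varphi\,dx'. \tag{4.6}$$

**First test function.** Let $y=x_1-2t+(N+1)\log t$, and set
$$\varphi=e^{x_1-2t}\psi(t,y),\qquad\psi=y+t^{-1/4}\big(y+\log(1+y)\big).$$
For $t\ge1$ we have $1\le\psi_y\le3$ and $\psi_{yy}\ge-1$. Hence
$$\Delta\varphi=e^{x_1-2t}(\psi+2\psi_y+\psi_{yy})\ge0 .$$
Moreover,
$$e^{2t-x_1}(\varphi_t+\Delta\varphi+\varphi)=\psi_t+\psi_{yy}+\frac{N+1}t\psi_y\le\frac{3(N+1)}t-t^{-1/4}\Big(\frac y{4t}+\frac1{(1+y)^2}\Big).$$
By (4.2), the right side is at most $3(N+1)/t-t^{-11/12}/16$, which is negative for large $t$. So (4.5) holds for large $t$.

On $\{y=0\}$ we have $\partial_1\varphi\le3t^{-N-1}$. By (4.4), the right side of (4.6) is at most $Ct^{-2}$. Therefore, for all large $t$,
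$$\int u(x,t)\,\big(x_1-2t+(N+1)\log t\big)_+\,e^{x_1-2t}\,dx\le C. \tag{4.7}$$

**Second test function.** Fix a large $T$ and any $R_0\ge\ell+1$. For $t\in[T/2,T]$, now let $y=x_1-2t+\ell\log T$. Define $R(t)$ by
$$R'=-j,\qquad j=\frac R{R-\ell}>1,\qquad R(T)=R_0 .$$
Then $R(t)\ge R_0+T-t$. With $\rho^2=y^2+|x'|^2$, set
$$\varphi=e^y\psi,\qquad\psi(t,y,x')=y\,R^{-\ell}\exp\Big(-\frac{\rho^2+4\ell^2}{4R}\Big).$$
With $\psi_t$ taken at fixed $y$,
$$\frac{\psi_t}\psi=\frac\ell R-\frac{j\rho^2}{4R^2},\qquad\frac{\Delta\psi}\psi=\frac{\rho^2}{4R^2}-\frac\ell R,\qquad\frac{\psi_y}\psi=\frac1y-\frac y{2R}.$$
It follows that
$$\frac{\varphi_t+\Delta\varphi+\varphi}\varphi=\frac{\psi_t+\Delta\psi}\psi=(1-j)\frac{\rho^2}{4R^2}\le0 .$$
Using $1-\ell/R=1/j$, we also get
$$\frac{\varphi_t+\varphi}\varphi=\frac{\psi_t-2\psi_y-\psi}\psi\le-\frac1j+\frac yR-\frac{jy^2}{4R^2}=-\frac1j\Big(1-\frac{jy}{2R}\Big)^2\le0 .$$
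So (4.5) holds.

Since $u$ is bounded, the right side of (4.6) is at most $CR^{-\ell+(N-1)/2}=CR^{-3/2}$. Its integral over $[T/2,T]$ is bounded.

At $t=T/2$ we have $e^yR^{-\ell}\le2^\ell e^{x_1-2t}$. Also $\ell\log T\le(N+1)\log(T/2)$ for large $T$. So (4.7) bounds $\int_{y>0}u\varphi$ at time $T/2$. We conclude that
$$\int_{y>0}u(x,T)\varphi(x,T)\,dx\le C,$$
with $C$ independent of $T$ and $R_0$.

**Pointwise bounds.** At time $T$ we have $y=x_1-X(T)$. Given $z\ge\ell+1$, choose $R_0=z^2$. On the unit ball $B$ centred at $(X(T)+z,0)$ we have $\varphi\ge C^{-1}z^{-2\ell}e^z$. Hence
$$\int_Bu(T)\le Ce^{-z/2}.$$
Since $u$ is bounded and uniformly Lipschitz, $u(x)^{N+1}\le C\int_{B_1(x)}u$. We use boundedness of $u$ for $z<\ell+1$, and (4.3) for bounded times. This gives
$$u\le Ce^{-\beta(|x|-X(t))}\qquad(t\ge1)$$
for every sufficiently small $\beta>0$.

Take $\beta$ so small that $1+\tau\beta X'-D\beta^2\ge\frac12$ for $t\ge1$. Then a large multiple of $e^{-\beta(x_1-X(t))}$ is a supersolution of the equation for $v$. By (4.3), it lies above $v$ at $t=1$. Since the direction is arbitrary, part 1 follows.

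Interpolating with the uniform $C^{2+\alpha}$ bound, and decreasing $\beta\in(0,1)$, we also obtain
$$u+|1-\gamma(v)|+|\nabla\gamma(v)|+|\Delta\gamma(v)|\le Ce^{-2\beta(|x|-X(t))}\qquad(t\ge1). \tag{4.8}$$

### 4.2 The lower bound at the front

Let $L\ge0$ and $z=|x|-X(t)-L$. The linear operator
$$\mathcal Lf=f_t-\Delta(\gamma(v)f)-(1-u)f$$
annihilates $u$. We construct a subsolution of the form
$$f=e^{-z}W,\qquad W=E\psi,\qquad E=e^{-z^2/(4t)},\qquad \psi=\Phi(z)+t^{-1/4}\Theta(z)-\frac{z^2}t,$$
where
$$\Phi=z-\frac{1-e^{-\beta z}}{2\beta},\qquad\Theta=2z-\log(1+z).$$
For $z\ge0$ we have $z/2\le\Phi\le z$ and $z\le\Theta\le2z$. So $\psi=0$ at $z=0$, and $\psi\le0$ at $z=3t$ when $t\ge1$.

We work on the set where $0<z<3t$ and $\psi>0$, for large $t$. There $\psi\le3z$ and $|\psi_z|+|\psi_{zz}|\le C$. Consequently,
$$|f|+|\nabla f|+|\Delta f|\le C(1+z)e^{-z}E. \tag{4.9}$$
The constants in this computation do not depend on $L$.

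A direct calculation gives
$$e^z(f_t-\Delta f-f)=W_t-W_{zz}+J\,(W_z-W),\qquad J=\frac\ell t-\frac{N-1}{|x|},$$
and
$$W_t-W_{zz}=E\Big(\psi_t-\psi_{zz}+\frac{z\psi_z}t+\frac\psi{2t}\Big).$$
Since $|x|\ge X(t)$, for large $t$ we have
$$0\le\frac3{2t}-\frac{C\log t}{t^2}\le J\le\frac\ell t .$$
Also $W_z\le E\psi_z\le CE$. Therefore
$$\frac{e^z}E(f_t-\Delta f-f)\le S\psi+\frac Ct+\frac{Cz\log t}{t^2},\qquad\text{where }\ S\psi=\psi_t-\psi_{zz}+\frac{z\psi_z-\psi}t .$$

We estimate $S$ on the three parts of $\psi$. We have
$$z\Phi'-\Phi\le\frac1{2\beta},\qquad z\Theta'-\Theta\le\log(1+z)\le\frac z{16}+C .$$
Hence
$$S\Phi\le-\frac\beta2e^{-\beta z}+\frac Ct,\qquad S\Big(-\frac{z^2}t\Big)=\frac2t,$$
$$S(t^{-1/4}\Theta)\le-t^{-1/4}\Big(\frac{3z}{16t}+\frac1{(1+z)^2}\Big)+\frac Ct .$$
For large $t$ we have $Czt^{-2}\log t\le zt^{-5/4}/16$. By (4.2), the remaining negative terms with the factor $t^{-1/4}$ dominate $C/t$. So there is $t_0$, independent of $L$, such that for $t\ge t_0$,
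$$f_t-\Delta f-f\le-\tfrac\beta2e^{-\beta z}\,e^{-z}E .$$

By (4.8) and (4.9),
$$|\mathcal Lf-(f_t-\Delta f-f)|\le Ce^{-2\beta L}(1+z)e^{-2\beta z}\,e^{-z}E .$$
Thus, for every sufficiently large $L$, we have $\mathcal Lf\le0$ wherever $f>0$ in the region $\{t\ge t_0,\ 0<z<3t\}$.

Fix such an $L$. Since $u(\cdot,t_0)>0$, there is $\varepsilon>0$ with $\varepsilon f\le u$ on the compact initial slice of this region. On its lateral boundary $f\le0$. The maximum principle gives $u\ge\varepsilon f$ throughout the region. Taking $z=1$, we obtain
$$\inf\{u(x,t):t\ge t_0,\ |x|=X(t)+L+1\}>0. \tag{4.10}$$

### 4.3 The lower bound behind the front

We use a compactness argument of the kind used for the nonlocal Fisher–KPP equation in [15]. Let
$$\Sigma=\{t\ge t_0,\ |x|\le X(t)+L+1\},$$
and suppose that $\inf_\Sigma u=0$. Let $(x_n,t_n)$ minimize $u$ on $\Sigma\cap\{t\le n\}$. Then $u(x_n,t_n)\to0$ and $t_n\to\infty$.

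By (4.10), these points eventually lie off the lateral boundary. So $u_t\le0$, $\nabla u=0$ and $\Delta u\ge0$ there. The equation then gives
$$\Delta\gamma(v)+1-u\le0\quad\text{at }(x_n,t_n). \tag{4.11}$$

By Theorem 1, a subsequence of the translates of $(u,v)$ by $(x_n,t_n)$ converges in $C^{2,1}_{\rm loc}$. The limit $(u_\infty,v_\infty)$ is a bounded solution on $\mathbb R^N\times\mathbb R$ with $u_\infty(0,0)=0$. The strong maximum principle gives $u_\infty=0$ for $t\le0$.

Then $v_\infty$ is a bounded solution of $\tau v_t=D\Delta v-v$ for all $t\le0$, so it also vanishes there. Hence the left side of (4.11) tends to $1$, a contradiction. Since $L$ can be arbitrarily large and $u>0$ for $t>0$, part 2 follows.

### 4.4 Convergence in the wake

The next lemma localizes the Lyapunov functional of [17].

**Lemma 4.1.** *Let $K_0<16D$. Let $(u,v)$ be a nonnegative solution of (4.1) on $\mathbb R^N\times\mathbb R$, bounded in $C^{2,1}$, with $\inf u>0$. Then $u\equiv v\equiv1$.*

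*Proof.* Choose $k$ with $K_0/(4D)<k<4$, and let $\eta=\exp(-\varepsilon\sqrt{1+|x|^2})$. Put
$$\mathcal E(t)=\int\eta\Big(u-1-\log u+\frac{k\tau}2(v-1)^2\Big).$$
Since $|\nabla\eta|\le\varepsilon\eta$, integration by parts gives
$$\begin{aligned}\mathcal E'\le&-\int\eta\Big(\gamma\frac{|\nabla u|^2}{u^2}+\gamma'\,\frac{\nabla u}u\cdot\nabla v+kD|\nabla v|^2\Big)\\&-\int\eta\Big((u-1)^2-k(u-1)(v-1)+k(v-1)^2\Big)\\&+C\varepsilon\int\eta\,\big(|u-1|+|v-1|\big)\big(|\nabla u|+|\nabla v|\big).\end{aligned}$$
By the choice of $k$, both quadratic forms are uniformly positive definite. For small $\varepsilon$ they absorb the last term, and $\mathcal E'\le-\mathcal E/C$. Since $\mathcal E$ is nonnegative and bounded on $\mathbb R$, it vanishes. ∎

Suppose that $t_n\to\infty$ and $X(t_n)-|x_n|\to\infty$. By part 2, every limit of the translates by $(x_n,t_n)$ satisfies $\inf u>0$. Lemma 4.1 gives part 3, and Theorem 3 is proved. ∎

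## 5. Proof of Theorem 4

In the normalization (4.1), we have $c_*=2$, and the wave equations are
$$(\gamma(V)U)''+cU'+U(1-U)=0,\qquad DV''+c\tau V'-V+U=0. \tag{5.1}$$
For $c\ge2$, let $\lambda\in(0,1]$ be the smaller root of $\lambda^2-c\lambda+1=0$.

Let $\mathcal K$ be the Green function of $-D\partial_z^2-c\tau\partial_z+1$ on $\mathbb R$. It is positive and Lipschitz, and both $\mathcal K$ and $\mathcal K'$ decay exponentially. For bounded solutions on $\mathbb R$, the second equation says that $V=\mathcal K*U$.

The following lemma is the argument by which Li and Wang [19] excluded slow waves.

**Lemma 5.1.** *Let $(U_n,V_n)$ be uniformly bounded positive solutions of (5.1) on $(-R_n,R_n)$, where $R_n\to\infty$ and $U_n(0)\to0$. Then $|c|\ge2$. Along a subsequence, $U_n'(0)/U_n(0)$ has a limit. This limit is at most $-\lambda$ if $c\ge2$, and it is positive if $c\le-2$.*

*Proof.* The $V_n$ are bounded in $C^2_{\rm loc}$, so the $U_n$ solve linear elliptic equations with locally uniformly bounded coefficients. By Harnack's inequality, $U_n/U_n(0)$ is bounded in $C^2_{\rm loc}$. In particular, $U_n\to0$ locally uniformly.

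Every limit of $V_n$ is a bounded solution of $DV''+c\tau V'-V=0$ on $\mathbb R$, and is therefore zero. So $V_n\to0$ in $C^2_{\rm loc}$. A subsequence of $U_n/U_n(0)$ thus converges in $C^1_{\rm loc}$ to a nonnegative solution of
$$h''+ch'+h=0\ \text{ on }\mathbb R,\qquad h(0)=1 .$$
Such a solution exists only if $|c|\ge2$. It is then a convex combination of the functions $e^{-sz}$ with $s^2-cs+1=0$, and the claims follow. ∎

**Necessity.** Apply the lemma to the translates $(U,V)(\cdot+z_n)$ of a wave, where $z_n\to+\infty$ and $U'(z_n)\le0$. Such points exist because $U>0$ and $U(+\infty)=0$. This gives $c\ge2$.

**Existence.** Let $c\ge2$. We add a small localized source, solve the resulting problem, and then remove the source. Fix a smooth $\chi\not\equiv0$, supported in $[0,1]$, with $0\le\chi\le1$. Let $\varepsilon\in(0,1]$.

*Step 1: a problem on $I=[-n,n]$, $n\ge2$.* For a constant $B$ chosen below, let
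$$\mathcal S=\{V\in C^1(I):0\le V\le B,\ |V'|\le B\}.$$
Given $V\in\mathcal S$, put $g=\gamma(V)\in(0,1]$ and consider
$$P''+c\,(P/g)'+P/g-P^2/g^2+\varepsilon\chi=0,\qquad P(\pm n)=0. \tag{5.2}$$
The constant $0$ is a subsolution, and the constant $2+c\|g'\|_\infty$ is a supersolution. So there is a solution between them. By the strong maximum principle and Hopf's lemma, every nonnegative solution is positive inside $I$ and satisfies $P'(-n)>0>P'(n)$.

The nonnegative solution is unique. Indeed, let $P_1,P_2$ be two such solutions, and let $s\ge1$ be minimal with $sP_1\ge P_2$. If $s>1$, then $sP_1$ is a strict supersolution, and the strong maximum principle and Hopf's lemma contradict minimality. So $P_1\ge P_2$, and by symmetry they are equal. By uniqueness and compactness, $P$ depends continuously on $V\in\mathcal S$.

Let $U=P/g$, extended by zero outside $I$. Multiply (5.2) by a smooth $\varphi>0$ and integrate. Since $[P'\varphi]_{-n}^n\le0$,
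$$\int U^2\varphi\le\int U\,(g\varphi''-c\varphi'+\varphi)+\varepsilon\int\chi\varphi. \tag{5.3}$$
Take $\varphi=1/\cosh(z-z_0)$, so that $|\varphi'|,|\varphi''|\le\varphi$. Young's inequality gives
$$\int_{z_0}^{z_0+1}U^2\le C(c)\qquad\text{for all }z_0 .$$
This bound does not depend on $V$, $B$, $n$ or $\varepsilon$.

We can therefore fix $B=B(c,D,\tau)$ so that $V\mapsto(\mathcal K*U)|_I$ maps $\mathcal S$ into itself. This map is continuous, and its image is bounded in $C^2(I)$. By Schauder's theorem it has a fixed point.

Next take $\varphi=e^{\lambda z}$ in (5.3). Since $g\lambda^2-c\lambda+1=(g-1)\lambda^2\le0$, we get
$$\int U^2e^{\lambda z}\,dz\le C\varepsilon. \tag{5.4}$$

*Step 2: the limit $n\to\infty$.* At the fixed points, $U,V,V',V''$ are bounded uniformly in $n$ and $\varepsilon$. By (5.2), so are $U'$ and $U''$ on $[-n+1,n-1]$.

A subsequence converges to a solution $(U_\varepsilon,V_\varepsilon)$ on $\mathbb R$ of (5.1), with $\varepsilon\chi$ added to the first equation. It satisfies (5.4), and it is bounded in $C^2$ uniformly in $\varepsilon$. The source forces $U_\varepsilon\not\equiv0$. Hence $U_\varepsilon>0$ and $V_\varepsilon>0$.

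*Step 3: the limit $\varepsilon\to0$.* The source vanishes for $z<0$. So there are $\delta,R>0$, independent of $\varepsilon$, such that
$$z\le-R\ \text{ and }\ U_\varepsilon(z)\le\delta\quad\Longrightarrow\quad U_\varepsilon'(z)\le-\tfrac\lambda2U_\varepsilon(z). \tag{5.5}$$
Otherwise, counterexamples with $\delta=1/n$ and $R=n$ would contradict Lemma 5.1.

By (5.4) and the Lipschitz bound, $U_\varepsilon\to0$ locally uniformly. In particular, $U_\varepsilon(-R)<\delta$ for small $\varepsilon$. By (5.5), as $z$ decreases from $-R$, the function $U_\varepsilon$ grows exponentially until it reaches $\delta$ at some point $z_\varepsilon$. The local convergence to zero forces $z_\varepsilon\to-\infty$.

At every point $z\le-R$ where $U_\varepsilon=\delta$, the derivative is negative. So $z_\varepsilon$ is the only such point. Therefore
$$U_\varepsilon>\delta\ \text{ on }(-\infty,z_\varepsilon),\qquad U_\varepsilon\le\delta e^{-\lambda(z-z_\varepsilon)/2}\ \text{ on }[z_\varepsilon,-R].$$

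A subsequence of $(U_\varepsilon,V_\varepsilon)(\cdot+z_\varepsilon)$ converges to a bounded solution $(U,V)$ of (5.1) on $\mathbb R$. It satisfies
$$U\ge\delta\ \text{ for }z\le0,\qquad U\le\delta e^{-\lambda z/2}\ \text{ for }z\ge0 .$$
The strong maximum principle gives $U>0$. Also $V=\mathcal K*U$ is positive and tends to $0$ at $+\infty$. So $(U,V)$ is a travelling wave.

**The limit at $-\infty$.** Let $K_0<16D$ and let $(U,V)$ be any travelling wave. Every limit of translates $(U,V)(\cdot+z_n)$ with $z_n\to-\infty$ gives a solution of (4.1) to which Lemma 4.1 applies. Hence $(U,V)(-\infty)=(1,1)$. ∎
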